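\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coker}{\operatorname{coker}}

\title{Morse numbers and null-cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 57R75, 57R65; secondary 57R20, 53C23}

\begin{document}

\begin{abstract}
We show that a null-cobordant closed oriented manifold of dimension $n\geq 5$ with $m$ handles bounds an oriented manifold
with at most $m/2+C_n$ handles. In these dimensions this answers Gromov's question about the Morse number of fillings, with
the optimal coefficient. If the filling is prescribed up to cobordism relative to its boundary, then only the absolute value of its
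signature has to be added to the bound.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of handles needed to fill a null-cobordant manifold. All manifolds are smooth,
compact and oriented. The Morse number $m(X)$ is the smallest number of handles in a handle decomposition of $X$.
Gromov~\cite[\S $5\frac{5}{7}$.I]{G3} raised the question of bounding the Morse number of an optimal null-cobordism of $M$
linearly in terms of $m(M)$. We prove:

\begin{thm}\label{t:main}
For every $n\geq 5$ there is a constant $C_n$ such that every null-cobordant closed oriented $n$-manifold $M$ bounds an
oriented manifold $W$ with
$$
m(W)\leq \tfrac12\, m(M)+C_n \ .
$$
\end{thm}

There is no assumption on the fundamental group, and $M$ may be disconnected. The coefficient $\frac12$ is optimal. In fact, the
estimate is sharp for each individual simply connected manifold:

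\begin{cor}\label{c:sharp}
If $M$ is as in Theorem~\ref{t:main} and is simply connected, then the smallest Morse number of a filling of $M$ lies between
$\frac12 m(M)$ and $\frac12 m(M)+C_n$.
\end{cor}

The closest earlier result that we know of is due to Manin and Weinberger~\cite[Section~2]{MW}. They report a linear bound for framed
manifolds of dimension $n\not\equiv 3 \pmod 4$, obtained from surgery and the theory of integral quadratic forms, and leave the oriented case open.
They also point out that, because of the $\rho$-invariant, no bound at all holds for cobordisms over $B\Z/2$. Morse numbers of bordism
and homology classes are studied further by Manin, Tshishiku and Weinberger~\cite{MTW}.
For Gromov's parallel question about volumes of fillings of bounded geometry, see~\cite{CDMW,MW}. The two problems are of a different nature.
A bound on the volume leaves finitely many manifolds to be filled, but a bound on the Morse number does not. So it is not clear in advance that
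any function of $m(M)$ will do.

A related result is Kotschick's theorem~\cite{K} that the multiples of the signature $\sigma$ are the only combinations of Pontryagin numbers
which are controlled by Betti numbers. His proof uses generators of the rational cobordism ring that depend on an integer parameter. This parameter makes
the Pontryagin numbers large, but it affects only the attaching maps of the handles, and not their number. We shall see that for manifolds
with boundary, too, everything except the signature can be absorbed into attaching maps. For a cobordism $W$ from $M_0$ to $M_1$, let $m(W,M_0)$ be the smallest
number of handles needed to build $W$ from $M_0\times [0,1]$.

\begin{thm}\label{t:rel}
Let $W$ be an oriented cobordism between closed, possibly empty, manifolds $M_0$ and $M_1$ of dimension $n\geq 5$. Then there is a cobordism $W'$
from $M_0$ to $M_1$ such that the closed manifold $W'\cup_{\partial}(-W)$ is null-cobordant, and
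$$
m(W',M_0)\leq \tfrac12\big(m(M_0)+m(M_1)\big)+|\sigma(W)|+C_n \ .
$$
\end{thm}

The signature term cannot be omitted, since $m(W',M_0)\geq|\sigma(W')|=|\sigma(W)|$. When both ends are empty, we get a sharp quantitative form of Kotschick's theorem:

\begin{cor}\label{c:closed}
For $n\geq 5$, the smallest Morse number of a manifold representing $\alpha\in\Omega_{n+1}$ lies between $|\sigma(\alpha)|$ and $|\sigma(\alpha)|+C_n$.
\end{cor}

In dimensions $4k\geq 8$, connected nonnegatively curved manifolds occur in infinitely many cobordism classes~\cite{DT,K}. Within each class they are uniformly
close to each other:

\begin{cor}\label{c:curv}
Let $M_0$ and $M_1$ be cobordant connected closed oriented manifolds of dimension $n\geq 5$, with sectional curvature $\geq -1$ and diameter $\leq D$.
Then they are joined by a cobordism whose number of handles is bounded in terms of $n$ and $D$.
\end{cor}

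To prove Theorem~\ref{t:main} we do not try to kill the low-dimensional homology of $M$, because characteristic classes obstruct this. Instead, following
Kreck's modified surgery~\cite{Kr}, we replace it by the homology of $BSO$. Section~\ref{s:below} shows that this takes one handle for each handle of $M$ below the middle
dimension, up to an error which does not depend on the size of the characteristic classes. In Section~\ref{s:middle} we treat the middle dimension, using
Kreck's cancellation theorem if $n$ is even, and a splitting theorem of Nikulin~\cite{N} or its elementary skew-symmetric counterpart if $n$ is odd. Kotschick's generators are used in Section~\ref{s:class}
to adjust the cobordism class at bounded cost. The final section contains the lower bound and the proof of Corollary~\ref{c:curv}.
Our methods do not settle the cases $n=3$ and $n=4$.

\section{Counting handles below the middle dimension}\label{s:below}

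Throughout, $n\geq 5$, and $O(1)$ denotes a quantity whose absolute value is bounded in terms of $n$ alone. Homology has integer coefficients.
The signature is taken to be zero in dimensions not divisible by four. We shall often turn handle decompositions upside down, which does not change the number of handles.

For a finitely generated abelian group $A$, let $d(A)$ be the minimal number of generators. Then $t(A)=d(A)-\rk A$ is the minimal number of generators of the torsion subgroup.

\begin{lem}\label{l:exact}
Let $A_1\to A_2\to A_3\to A_4$ be an exact sequence of finitely generated abelian groups with $d(A_1),d(A_4)\leq c$. Then
$|d(A_2)-d(A_3)|\leq c$ and $|t(A_2)-t(A_3)|\leq 2c$.
\end{lem}
\begin{proof}
The function $d$ is subadditive in extensions, and does not increase on passing to subgroups or quotients. If $I$ is the image of $A_2$ in $A_3$, then both $d(A_2)$
and $d(A_3)$ therefore lie between $d(I)$ and $d(I)+c$. The same holds for the ranks.
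\end{proof}

For a space or a pair $X$ we set
$$
\mu_i(X)=d(H_i(X))+t(H_{i-1}(X)) \ .
$$
A free chain complex with the homology of $X$ has rank at least $\mu_i(X)$ in degree $i$. For a closed $n$-manifold $M$ we have
$\chi(M)=\sum(-1)^i\mu_i(M)$, and $\mu_i(M)=\mu_{n-i}(M)$ by Poincar\'e duality. We recall the existence of minimal handle decompositions.

\begin{thm}\label{t:Smale}{\rm (Smale~\cite{S}, Barden~\cite{B}; see also~\cite{Sh})}
Let $X$ be a simply connected manifold. Suppose that $X$ is closed of dimension $\geq 5$, or that it has dimension $\geq 6$ and simply connected boundary.
Then $m(X)=\sum_i\mu_i(X)$.
\end{thm}

The first step is to remove the fundamental group.

\begin{lem}\label{l:pi1}
Let $M$ be a non-empty closed $n$-manifold. There is a cobordism from $M$ to a simply connected manifold $M'$, consisting of $a$ handles of indices $1$ and $2$, such that
$$
a+\tfrac12\sum_i\mu_i(M')\leq\tfrac12\, m(M) \ .
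$$
\end{lem}
\begin{proof}
Take a decomposition of $M$ with $m(M)$ handles, ordered by index, and let $h_i$ be the number of $i$-handles. Terms with index $n/2$ are to be read as zero if $n$ is odd.
Turning the decomposition upside down if necessary, we may assume
\begin{equation}\label{eq:half}
\sum_{i<n/2}h_i+\tfrac12 h_{n/2}\leq\tfrac12\, m(M) \ .
\end{equation}
By minimality, each component of $M$ has just one $0$-handle. Together with the $1$-handles of that component, it forms a boundary connected sum of copies of $S^1\times D^{n-1}$.
We perform surgery on the $h_1$ core circles. This replaces each $S^1\times D^{n-1}$ by $D^2\times S^{n-2}$, and so trades the $1$-handles for $(n-2)$-handles.
Then we join the components by $h_0-1$ connected sums in the interiors of the $0$-handles, which trades all but one of the $0$-handles for $(n-1)$-handles.

The trace of these surgeries has $a=h_0+h_1-1$ handles. The resulting manifold $M'$ has one $0$-handle and no $1$-handles, so it is simply connected.
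As $n-2>n/2$, it has $h_i$ handles of index $i$ for $2\leq i\leq n/2$. Thus
$$
\tfrac12\sum_i\mu_i(M')=\sum_{i<n/2}\mu_i(M')+\tfrac12\mu_{n/2}(M')\leq 1+\sum_{2\leq i<n/2}h_i+\tfrac12h_{n/2} \ ,
$$
and the claim follows from~\eqref{eq:half}.
\end{proof}

Let $B=BSO$. This space is simply connected, and each of its homology groups is finitely generated. The Gauss map of a manifold $X$ is the map $X\to B$ classifying
the stable normal bundle. We treat it as an inclusion by passing to the mapping cylinder. It is $r$-connected if $\pi_i(B,X)=0$ for $i\leq r$.

We need the basic fact of surgery below the middle dimension, see~\cite[Chapter~1]{W2} or~\cite{Kr}. If $2(j-1)<\dim X$, then any finite set of elements of $\pi_j(B,X)$
can be represented by the cores of $j$-handles attached to the interior of $X\times\{1\}\subset X\times[0,1]$, with the Gauss map extended over the handles.
In particular, finitely many surgeries in the interior of a $2k$-manifold make its Gauss map $k$-connected.

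\begin{prop}\label{p:below}
Let $M$ be a non-empty closed $n$-manifold, and $q=\lfloor n/2\rfloor$. There are an integer $\mu\geq 0$ and a cobordism $V$ from $M$ to a manifold $N$ with $q$-connected Gauss map,
consisting of $h$ handles of index $\leq q$, such that the following holds.
\begin{enumerate}
\item If $n=2q$, then $h\leq\frac12 m(M)-\frac12\mu+O(1)$ and $(-1)^q\chi(N)=\mu+O(1)$.
\item If $n=2q+1$, then $h\leq\frac12 m(M)-\mu+O(1)$ and $d(H_q(N))\leq\mu+O(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with the cobordism from $M$ to $M'$ given by Lemma~\ref{l:pi1}. Write $\mu_i=\mu_i(M')$, and put $\mu=\mu_q$.

Starting from $V_1=M'\times[0,1]$, we construct simply connected cobordisms $V_1\subset\ldots\subset V_q$ such that $V_j$ is obtained from $V_{j-1}$ by attaching $j$-handles and has
$j$-connected Gauss map. Given $V_{j-1}$, let
$$
A_j=H_j(B,V_{j-1})\cong\pi_j(B,V_{j-1}) \ ,
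$$
where the isomorphism is that of the relative Hurewicz theorem. Suppose $j\leq q$. Seen from its outgoing boundary $\partial_+V_{j-1}$, the cobordism $V_{j-1}$ has only handles of index
$\geq n+2-j>j$. Hence $\pi_j(B,\partial_+V_{j-1})$ surjects onto $A_j$. We define $V_j$ by attaching $d(A_j)$ handles whose cores generate $A_j$. Then $H_j(B,V_j)=0$, so the
Gauss map of $V_j$ is $j$-connected.

To count the handles, consider the exact sequence of the triple $(B,V_j,V_{j-1})$:
$$
0\longrightarrow H_{j+1}(B,V_{j-1})\longrightarrow A_{j+1}\longrightarrow\Z^{d(A_j)}\longrightarrow A_j\longrightarrow 0 \ .
$$
The first group is $H_{j+1}(B,M')$, because $V_{j-1}$ has only handles of index $<j$. The kernel of the map onto $A_j$ is free of rank $t(A_j)$. Therefore
$$
A_{j+1}\cong H_{j+1}(B,M')\oplus\Z^{t(A_j)} \ .
$$
Since $A_2=H_2(B,M')$ and $H_1(B,M')=0$, it follows that $d(A_j)=\mu_j(B,M')$ for $2\leq j\leq q+1$. We apply Lemma~\ref{l:exact} to the sequences
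$$
H_i(B)\longrightarrow H_i(B,M')\longrightarrow H_{i-1}(M')\longrightarrow H_{i-1}(B) \ .
$$
The characteristic classes of $M'$ influence the maps in these sequences, but the estimate in the lemma does not depend on the maps. We obtain
\begin{equation}\label{eq:count}
d(A_j)=\mu_{j-1}+O(1)\qquad\text{for }2\leq j\leq q+1 \ .
\end{equation}

Let $V$ be the union of $V_q$ with the cobordism from Lemma~\ref{l:pi1}, and let $N=\partial_+V_q$. By~\eqref{eq:count} we have $h=a+\sum_{i<q}\mu_i+O(1)$.
The sum $\sum_{i<q}\mu_i$ equals $\frac12\sum_i\mu_i-\frac12\mu$ if $n=2q$, and $\frac12\sum_i\mu_i-\mu$ if $n=2q+1$. So both bounds on $h$ follow from Lemma~\ref{l:pi1}.

Seen from $N$, the handles of $V_q$ have index $\geq n+1-q\geq q+1$. Thus the inclusion $N\subset V_q$ is $q$-connected, and so is the Gauss map of $N$.
If $n=2q+1$, these indices are at least $q+2$, and $H_q(N)\cong H_q(V_q)$. The exact sequence $A_{q+1}\to H_q(V_q)\to H_q(B)$ and~\eqref{eq:count} then give
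$d(H_q(N))\leq\mu+O(1)$.

If $n=2q$, then $\chi(M')+\chi(N)=2\chi(V_q)$, and so
\begin{alignat*}{1}
\chi(N)&=\chi(M')+2\sum_{j=2}^q(-1)^jd(A_j)\\
&=(-1)^q\mu_q+2\sum_{i<q}(-1)^i\mu_i-2\sum_{i<q}(-1)^i\mu_i+O(1)=(-1)^q\mu+O(1) \ .
\end{alignat*}
This proves the remaining assertion.
\end{proof}

Note that $N$ is simply connected, because $q\geq 2$.

\section{The middle dimension}\label{s:middle}

For even $n$ we shall use the following case of Kreck's cancellation theorem. In the language of~\cite{Kr}, it concerns manifolds of normal $(q-1)$-type $BSO$.

\begin{thm}\label{t:Kreck}{\rm (Kreck~\cite[Theorems~D and~5]{Kr})}
Let $q\geq 3$, and let $N_0$ and $N_1$ be cobordant closed oriented $2q$-manifolds with $q$-connected Gauss maps and with the same Euler characteristic. Then
$N_0\,\#\,(S^q\times S^q)$ and $N_1\,\#\,(S^q\times S^q)$ are orientation-preservingly diffeomorphic.
\end{thm}

For odd $n$ we shall remove summands $S^k\times S^k$ from a filling. In both cases the following observation is needed.

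\begin{lem}\label{l:sum}
A connected $2k$-manifold $X$, with $k\geq 3$, has $k$-connected Gauss map if and only if $X\,\#\,(S^k\times S^k)$ does.
\end{lem}
\begin{proof}
As $S^k\times S^k$ is stably parallelizable, the Gauss map of the connected sum factors up to homotopy through the collapsing map to $X$. The latter is bijective on $\pi_1$ and on $H_i$ for
$i<k$, and is surjective on $H_k$. The claim follows from the relative Hurewicz theorem.
\end{proof}

By a lattice we mean a finitely generated free abelian group $L$ with a symmetric or skew-symmetric integral form, which may be degenerate. We write
$$
\delta(L)=d\big(\coker(L\longrightarrow L^*)\big) \ .
$$
A hyperbolic pair consists of $e,f\in L$ with $e\cdot e=f\cdot f=0$ and $e\cdot f=1$.

\begin{lem}\label{l:lattice}
Let $L$ be a lattice.
\begin{enumerate}
\item If $L$ is symmetric and even, and $\rk L\geq\delta(L)+|\sigma(L)|+3$, then $L$ contains a hyperbolic pair.
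\item If $L$ is skew-symmetric and $\rk L\geq\delta(L)+4$, then $L$ contains two mutually orthogonal hyperbolic pairs.
\end{enumerate}
\end{lem}
\begin{proof}
Splitting off the radical lowers $\rk L$ and $\delta(L)$ by the same amount. So we may assume that $L$ is non-degenerate. In the first case $L$ is then indefinite.
By a theorem of Nikulin~\cite[Corollary~1.13.5]{N}, an indefinite non-degenerate even lattice with $\rk L\geq d(L^*/L)+3$ has a hyperbolic plane as an orthogonal summand.

In the second case $L$ is an orthogonal sum of planes with bases $e_i,f_i$, where the numbers $a_i=e_i\cdot f_i$ are positive and $a_i$ divides $a_{i+1}$. Then $\delta(L)$ is twice the number of
indices $i$ with $a_i>1$. Hence $a_1=a_2=1$.
\end{proof}

\begin{prop}\label{p:odd}
Let $n=2k-1$, and let $N$ be a null-cobordant closed $n$-manifold with $(k-1)$-connected Gauss map. Let $s$ be an integer, with $s=0$ if $k$ is odd. Then $N$ bounds a manifold $W$ with
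$\sigma(W)=s$ and
$$
m(W)\leq d(H_{k-1}(N))+|s|+O(1) \ .
$$
\end{prop}
\begin{proof}
There are fillings of signature $s$, since for even $k$ we can add copies of $\pm\C P^k$ to a given filling. Surgeries in the interior preserve the signature, and can be used to make the Gauss map $k$-connected.
Among all fillings of signature $s$ with $k$-connected Gauss map, we choose $W$ with minimal Betti number $b_k(W)$. It is simply connected, and by Lemma~\ref{l:sum} it has no connected summand $S^k\times S^k$.

Set $c=d(H_k(B))$. We claim that
\begin{equation}\label{eq:bk}
b_k(W)<d(H_{k-1}(N))+|s|+4c+4 \ .
\end{equation}
Let $\Lambda=H_k(W)/\text{torsion}$, with the intersection form. Its adjoint is induced by the composition
$$
H_k(W)\longrightarrow H_k(W,N)\cong H^k(W)\longrightarrow\Lambda^* \ .
$$
The last map is onto, and the cokernel of the first one embeds in $H_{k-1}(N)$. Thus $\delta(\Lambda)\leq d(H_{k-1}(N))$.

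Let $L\subset\Lambda$ be the image of the kernel of $H_k(W)\to H_k(B)$. Then $d(\Lambda/L)\leq c$, which implies $\rk L\geq b_k(W)-c$ and, for even $k$, $|\sigma(L)|\leq|s|+c$.
The adjoint of the form on $L$ is the composition $L\to\Lambda\to\Lambda^*\to L^*$. Here the first and last maps have cokernels $\Lambda/L$ and $\operatorname{Ext}(\Lambda/L,\Z)$.
Hence $\delta(L)\leq\delta(\Lambda)+2c$. If~\eqref{eq:bk} fails, we therefore have
\begin{equation}\label{eq:large}
\rk L\geq\delta(L)+|s|+c+4 \ .
\end{equation}

Since $\pi_{k+1}(B,W)\cong H_{k+1}(B,W)$, every element of $L$ is represented by a map $S^k\to W$ which becomes null-homotopic in $B$. As $W$ is simply connected and $k\geq 3$, the Whitney trick
allows us to take this map to be an embedding. Its normal bundle is stably trivial. We now use~\eqref{eq:large} to find a hyperbolic pair represented by spheres with trivial normal bundles.

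If $k$ is even, a stably trivial oriented bundle of rank $k$ over $S^k$ is determined by its Euler number, and this number is even. So $L$ is even, and Lemma~\ref{l:lattice} provides a hyperbolic pair.
The corresponding spheres have self-intersection zero, and hence trivial normal bundles.

If $k$ is odd, Lemma~\ref{l:lattice} provides orthogonal hyperbolic pairs $e_1,f_1$ and $e_2,f_2$. For $k=3$ and $k=7$, stably trivial bundles of rank $k$ over $S^k$ are trivial, and either pair will do.
For other odd $k$ these bundles form a group $\Z/2$. By the Whitney trick we represent the four classes by spheres whose only intersections are one transverse point for each pair.
Joining neighbourhoods of the two pairs by a $1$-handle gives a $(k-1)$-connected stably parallelizable manifold $P\subset W$. Normal bundles of embedded spheres define a function
$\psi\colon H_k(P)\to\Z/2$ with
$$
\psi(x+y)=\psi(x)+\psi(y)+x\cdot y \pmod 2 \ ;
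$$
see~\cite{W1} or~\cite[\S 8]{KM}. At least one of $e_1$, $e_2$ and $e_1+e_2$ is a zero of $\psi$. Call it $e$, and choose $f\in\{f_1,f_2\}$ with $e\cdot f=1$. Replacing $f$ by $e+f$ if necessary, we also have $\psi(f)=0$.

In all cases, one more application of the Whitney trick yields two embedded $k$-spheres with trivial normal bundles which meet transversely in one point. A neighbourhood of their union is the complement of an open disk in
$S^k\times S^k$. This contradicts the choice of $W$, and proves~\eqref{eq:bk}.

It remains to look at the other homology groups. For $i<k$ we have $H_i(W)\cong H_i(B)$. The inclusion $N\subset W$ is $(k-1)$-connected, so by duality $H_k(W)$ is free and $H_i(W)=0$ for $i>k$.
Theorem~\ref{t:Smale} now gives $m(W)=b_k(W)+O(1)$, and the proposition follows from~\eqref{eq:bk}.
\end{proof}

Putting the pieces together, we obtain small cobordisms of any given signature.

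\begin{prop}\label{p:cob}
Let $M_0$ and $M_1$ be cobordant closed $n$-manifolds, possibly empty. Let $s$ be an integer, with $s=0$ unless $n\equiv 3\pmod 4$. Then there is a cobordism $W$ from $M_0$ to $M_1$ with $\sigma(W)=s$ and
$$
m(W,M_0)\leq\tfrac12\big(m(M_0)+m(M_1)\big)+|s|+O(1) \ .
$$
\end{prop}
\begin{proof}
An empty end can be exchanged for $S^n$ at the cost of one handle, so we assume that both ends are non-empty.

Suppose first that $n=2q$, and write $S=S^q\times S^q$. Applying Proposition~\ref{p:below} to $M_0$ and $M_1$ gives manifolds $N_0$ and $N_1$, and integers $\mu,\mu'\geq 0$. The two cobordisms together have at most
\begin{equation}\label{eq:sofar}
\tfrac12\big(m(M_0)+m(M_1)\big)-\tfrac12(\mu+\mu')+O(1)
\end{equation}
handles. Since $N_0$ and $N_1$ are cobordant, their Euler characteristics have the same parity, and
$$
r=\tfrac12(-1)^q\big(\chi(N_0)-\chi(N_1)\big)=\tfrac12(\mu-\mu')+O(1)
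$$
is an integer. By symmetry we may assume $r\geq 0$. Then $N_0$ and $N_1\,\#\,rS$ have the same Euler characteristic. By Lemma~\ref{l:sum} and Theorem~\ref{t:Kreck},
$$
N_0\,\#\,S\cong N_1\,\#\,(r+1)S \ .
$$
Connected sum with $S$ is the effect of attaching a trivial $q$-handle. So $N_0$ and $N_1$ are joined by a cobordism with $r+2$ handles. Adding this number to~\eqref{eq:sofar} gives the claim.

Now let $n=2q+1$. We first show that a non-empty null-cobordant $M$ has a filling of signature $s$ with at most $\frac12m(M)+|s|+O(1)$ handles. Take $V$, $N$ and $\mu$ from Proposition~\ref{p:below}.
By Proposition~\ref{p:odd}, $N$ has a filling of signature $s$ with at most $\mu+|s|+O(1)$ handles. Gluing it to $V$ gives a filling of $M$ with the required number of handles.
As $V$ has no handles of index $q+1$, the map $H_{q+1}(M)\to H_{q+1}(V)$ is onto, and the intersection form of $V$ vanishes. By Novikov additivity the filling of $M$ has signature $s$.

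The group $\Omega_n$ is finite~\cite{T}. Fix a non-empty representative for each of its elements, and let $Z$ be the one cobordant to $M_0$ and $M_1$. Then $m(Z)=O(1)$. By the previous paragraph there are
cobordisms $W_0$ from $M_0$ to $Z$ and $W_1$ from $M_1$ to $Z$, of signatures $s$ and $0$, with $m(W_i)\leq\frac12m(M_i)+|\sigma(W_i)|+O(1)$. Thus $W_i$ is obtained from $(M_i\sqcup Z)\times[0,1]$ by attaching $m(W_i)$ handles.
Since $Z\times[0,1]$ can be built from $m(Z)$ handles, we have $m(W_i,M_i)\leq m(W_i)+m(Z)$. The union $W_0\cup_Z(-W_1)$ is the desired cobordism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Proposition~\ref{p:cob} with $M_0=\emptyset$, $M_1=M$ and $s=0$.
\end{proof}

\section{Adjusting the cobordism class}\label{s:class}

For $j\geq 2$ and $c\in\Z$, let $X^j_c$ be the projectivisation of the complex vector bundle of rank $2j-1$ over $S^4$ with second Chern number $c$. This is a manifold of dimension $4j$.

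\begin{thm}\label{t:K}{\rm (Kotschick~\cite{K})}
The signature of $X^j_c$ is zero, and its Pontryagin numbers are $c$ times those of $X^j_1$. The ring $\Omega_{\star}\otimes\Q$ is the polynomial ring on the classes of $\C P^2$ and of the $X^j_1$ with $j\geq 2$.
\end{thm}

The next statement is implicit in~\cite{K}. We include the short argument needed to pass from rational to integral cobordism.

\begin{prop}\label{p:zero}
Every class of signature zero in $\Omega_{n+1}$ has a representative with $O(1)$ handles.
\end{prop}
\begin{proof}
The group $\Omega_{n+1}$ is finitely generated, and it is finite unless $n+1=4i$; see~\cite{T}. So we assume $n+1=4i$. For a partition $I\neq(1,\ldots,1)$ of $i$, form the corresponding product of the generators in
Theorem~\ref{t:K}. Choose one of its factors $X^j_1$ and replace it by $X^j_c$. Call the result $Y_I(c)$. Then $[Y_I(c)]$ and $c\,[Y_I(1)]$ have the same Pontryagin numbers, so they differ by a torsion element.
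The manifold $Y_I(c)$ is simply connected, and by the Leray--Hirsch theorem its homology groups do not depend on $c$. Therefore $m(Y_I(c))=O(1)$ by Theorem~\ref{t:Smale}.

The classes $[Y_I(1)]$ form a basis of the kernel of the signature on $\Omega_{4i}\otimes\Q$. Hence they generate a subgroup of finite index in the kernel of the signature on $\Omega_{4i}$.
It follows that every class of signature zero can be written as
$$
\sum_I\,[Y_I(c_I)]+\beta \ ,
$$
with $c_I\in\Z$ and with $\beta$ in a fixed finite set, namely the set of sums of a coset representative and a torsion element. We fix a manifold representing each $\beta$, and take the disjoint union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rel}]
Let $W_0$ be the cobordism from $M_0$ to $M_1$ given by Proposition~\ref{p:cob} with $s=\sigma(W)$. By Novikov additivity, the closed manifold $W\cup_{\partial}(-W_0)$ has signature zero. By Proposition~\ref{p:zero} it is
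cobordant to a manifold $Y$ with $m(Y)=O(1)$. Then $W'=W_0\sqcup Y$ satisfies the required estimate, and
$$
[W'\cup_{\partial}(-W)]=[Y]-[W\cup_{\partial}(-W_0)]=0 \ . \qedhere
$$
\end{proof}

Corollary~\ref{c:closed} is the case $M_0=M_1=\emptyset$.

\section{Sharpness and further consequences}

The lower bound for fillings is a form of the principle that half of the homology of a boundary survives in the interior.

\begin{proof}[Proof of Corollary~\ref{c:sharp}]
Let $W$ be any filling of $M$. A minimal handle decomposition of $W$ and its dual show that the chain complexes $C_*(W)$ and $C_*(W,M)$ are both chain equivalent to free complexes of total rank $m(W)$.
Up to a shift in degree, the mapping cone of $C_*(W)\to C_*(W,M)$ has the homology of $M$. Thus $\sum_i\mu_i(M)\leq 2m(W)$. For simply connected $M$ the left hand side is $m(M)$ by Theorem~\ref{t:Smale}.
The upper bound is Theorem~\ref{t:main}.
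\end{proof}

\begin{ex}
The additive constant cannot be dropped. An exotic $7$-sphere is null-cobordant and has Morse number $2$. It has no filling with a single handle, since such a filling would be a disk.
\end{ex}

Corollary~\ref{c:curv} does not require a bound on the Morse numbers of the given manifolds, because we can first make them simply connected.

\begin{proof}[Proof of Corollary~\ref{c:curv}]
By Gromov's theorems~\cite{G1,G2} there is a constant $C=C(n,D)$ such that $\pi_1(M_i)$ is generated by at most $C$ elements, and the total Betti number of $M_i$ over any field is at most $C$.
Surgery on circles representing the generators gives a simply connected manifold $M_i'$. Each surgery changes the total Betti number by at most $2$, so that of $M_i'$ is at most $3C$ over any field.
For a finitely generated abelian group $A$, the number $d(A)$ is the maximum over all primes $p$ of the dimension of $A\otimes\Z/p$. Hence $d(H_j(M_i'))\leq 3C$ for all $j$, and Theorem~\ref{t:Smale} gives
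$m(M_i')\leq 6(n+1)C$. We join $M_0'$ to $M_1'$ using Proposition~\ref{p:cob} with $s=0$, and add the traces of the surgeries at both ends.
\end{proof}

We end with the dimensions not covered by Theorem~\ref{t:main}. For $n=1$ and $n=2$ the inequality holds with $C_n=0$, as one sees by filling with disks and handlebodies. For $n=3$ our argument would need the Whitney trick in a
smooth four-manifold, and for $n=4$ it would need Theorem~\ref{t:Kreck} for smooth four-manifolds. We do not know whether a linear bound holds in these two dimensions.

\end{document}
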